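\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\lsm}{\lesssim}
\newcommand{\nms}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\keywords{$l^2$ decoupling, efficient congruencing, Schatten classes, quantum tori}
\subjclass[2020]{Primary 42B15; Secondary 46L52}
\title[Noncommutative $l^2$ decoupling]{Noncommutative $l^2$ decoupling for the paraboloid}
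\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove $l^2$ decoupling for the paraboloid, in every dimension and in the full range of exponents, for functions with values in a Schatten class. Strichartz estimates on all quantum tori and an incidence bound follow. As in efficient congruencing, the argument only ever compares two caps, and it does not use the multilinear Kakeya inequality.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq1$ and $n:=d+1$. For a matrix-valued function $f:\R^n\to M_m(\C)$, put
$$\nms{f}_p:=\Big(\int_{\R^n}\tr\,(f^*f)^{p/2}\Big)^{1/p}.$$
Fix $A\geq1$ and let $0<\delta\leq1$. A \emph{$\delta$-family} is a collection of Schwartz functions $f_\theta:\R^n\to M_m(\C)$, indexed by a $\delta$-separated subset of the closed unit ball of $\R^d$, such that $\widehat{f_\theta}$ is supported in
\begin{equation}\label{cap}
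\{(\xi,\eta):|\xi-\theta|\leq A\delta,\ |\eta-|\xi|^2|\leq A\delta^2\}.
\end{equation}
We write $f:=\sum_\theta f_\theta$, and $f_I:=\sum_{\theta\in I}f_\theta$ for $I\subset\R^d$. Denote by $D_p(\delta)$ the least constant for which
$$\nms{f}_p\leq D_p(\delta)\Big(\sum_\theta\nms{f_\theta}_p^2\Big)^{1/2}$$
holds for all $\delta$-families and \emph{all matrix sizes} $m$. Trivially $D_p(\delta)\lsm\delta^{-d/2}$.

For $m=1$, Bourgain and Demeter \cite{bd} proved the bound $O_\vep(\delta^{-\vep})$ for $2\leq p\leq2(d+2)/d$, and this range cannot be enlarged. Their proof decides at each point whether the large caps lie near a hyperplane, and otherwise multiplies the moduli of $d+1$ of them. Neither operation is available for matrices.

Whether decoupling and the related methods of restriction theory have noncommutative versions is a question raised by Lai \cite{lai} and by Hong, Lai and Wang \cite{hlw}. The latter paper proves the Stein--Tomas theorem on quantum Euclidean spaces. In two dimensions, Bochner--Riesz means are treated in \cite{lai}, and local smoothing in \cite{hlw2} and recently by Lai and Liu \cite{lailiu}. Samuelsen \cite{sam} deduces a decoupling inequality for operators with boundedly supported Fourier--Wigner transform from the scalar one, which is a different problem from that for operator-valued functions. Our main result is the noncommutative form of the Bourgain--Demeter theorem.

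\begin{thm}\label{main}
For $d\geq1$, $2\leq p\leq2(d+2)/d$ and $\vep>0$, we have $D_p(\delta)\lsm_{d,A,\vep}\delta^{-\vep}$.
\end{thm}

Since $m$ is arbitrary, this covers functions with values in the Schatten class $S^p$. The $l^p$ form of decoupling follows by H\"older's inequality, but the applications below use the $l^2$ form. Write $e(a):=e^{2\pi ia}$.

\begin{cor}\label{discrete}
For $2\leq p\leq2(d+2)/d$ and matrices $a_\xi$, $\xi\in\Z^d$,
$$\Big\|\sum_{|\xi|\leq N}a_\xi e(\xi\cdot x+|\xi|^2t)\Big\|_{L^p(\mathbb{T}^{d+1};S^p)}\lsm_{d,\vep}N^\vep\Big(\sum_\xi\nms{a_\xi}_{S^p}^2\Big)^{1/2}.$$
\end{cor}

For even $p$ this follows from the scalar case by expanding the trace, but $2(d+2)/d$ is an even integer only when $d\leq2$.

For a real antisymmetric matrix $\vartheta$, the quantum torus $\mathbb{T}^d_\vartheta$ is generated by unitaries with $U_kU_l=e(\vartheta_{kl})U_lU_k$. Its trace is $1$ on the identity and $0$ on $U^\xi:=U_1^{\xi_1}\cdots U_d^{\xi_d}$ for $\xi\neq0$; see \cite{cxy}.

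\begin{cor}\label{strichartz}
For $2\leq p<\infty$ and $a_\xi\in\C$, uniformly in $\vartheta$,
$$\Big\|\sum_{|\xi|\leq N}a_\xi e(|\xi|^2t)U^\xi\Big\|_{L^p([0,1];L^p(\mathbb{T}^d_\vartheta))}\lsm_{d,p,\vep}N^\vep\big(1+N^{\frac d2-\frac{d+2}{p}}\big)\nms{a}_{l^2}.$$
\end{cor}

\begin{cor}\label{incidence}
Let $P,P'\subset\Z^{d+1}$ be finite and $\Omega\subset\{\xi\in\Z^d:|\xi|\leq N\}$. The number of pairs $(y,y')\in P\times P'$ with $y-y'\in\{(\xi,|\xi|^2):\xi\in\Omega\}$ is
$$\lsm_{d,\vep}N^\vep|\Omega|^{\frac{2}{d+4}}(|P||P'|)^{\frac{d+2}{d+4}}.$$
\end{cor}

The exponents are sharp in Corollary \ref{strichartz} when $\vartheta=0$, and in Corollary \ref{incidence} when $\Omega$ is the whole ball and $P=P'$ is an $N\times\dots\times N\times N^2$ box. Our proof is by compactness and gives no effective dependence on $\vep$.

\subsection{Further notation}
In Sections \ref{resc}--\ref{proof},
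$$p:=\frac{2(d+2)}{d},\qquad q:=\frac p2,\qquad r:=\frac{d+2}{2},\qquad\text{so}\quad\frac1q+\frac1r=1,\quad\frac2q+\frac1r=\frac nr.$$
Put $\tau(g):=\int\tr g$ and $\ip{\phi}{\psi}:=\tau(\psi^*\phi)$. Inequalities between matrices refer to the positive semidefinite order. We use H\"older's inequality and complex interpolation for the norms $\nms{\cdot}_s$ (see \cite{px}), the identity $\nms{g}_p=\max\{\nms{gb}_2:\nms{b}_{2r}\leq1\}$, and, for scalar $\varphi$,
\begin{equation}\label{cs}
gh^*+hg^*\leq gg^*+hh^*,\qquad(g*\varphi)(g*\varphi)^*\leq\nms{\varphi}_1\,(gg^*)*|\varphi|.
\end{equation}
The vector $v(\xi):=(-2\xi,1)$ is normal to the paraboloid above $\xi$. For $0\leq j\leq d$, $V_j\subset\R^d\times\{0\}$ is the span of the first $j$ coordinate vectors. Cubes are half-open.

\subsection{Outline of the argument}
If Theorem \ref{main} fails, there is a sequence of families $f$ of norm comparable to $1$ whose pieces of diameter $\sigma$ gain a factor $\sigma^\ld$. We view the products $fb$, with $\nms{b}_{2r}\leq1$, as vectors in a limiting Hilbert space. On that space we construct self-adjoint operators $\bX_Y$ attached to subspaces $Y\subset\R^n$. On the indicator function of a set, $\bX_Y$ measures how sparse the set is along $Y$, averaged over many scales, less the share $\dim Y/n$ of its total sparsity. In particular $\bX_{\{0\}}=\bX_{\R^n}=0$. There are three steps.
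\begin{enumerate}
\item The operators attached to nested subspaces commute (Lemma \ref{implement}).
\item For a small cap $J$ centered at $\xi$, the vector $f_Jb$ lies in the spectral subspace $\{\bX_{V_j+\R v(\xi)}\leq\bX_{V_j}-\ld/4\}$ (Proposition \ref{key}).
\item The component of $fb$ in $\{\bX_{V_j}\leq a\}$ is small if $a<\ld/4$ (Lemma \ref{recursion}).
\end{enumerate}
For $j=d$, (3) is immediate from (2). To pass from $j+1$ to $j$, cut the frequencies into slabs parallel to $V_j$. By (1), (2) and the case $j+1$, the components coming from distinct slabs are almost orthogonal, and each slab decouples by induction on $d$. The case $j=0$ says that $f$ is small, a contradiction.

\subsection{Relation to efficient congruencing as in \cite{li}}
Li's proof of decoupling for the parabola \cite{li}, modelled on Wooley's efficient congruencing \cite{wooley}, treats two separated caps asymmetrically. One serves as a weight that is constant along tubes, and the other is split by $L^2$ orthogonality against this weight. The roles are then exchanged, and a gain accumulates as the scale doubles. See \cite{glyz} for the moment curve. The feature we exploit is that only two objects interact, since $\tr(gh)\geq0$ for two positive matrices but not for three. Lemma \ref{orth} is our form of the orthogonality step, Proposition \ref{key} collects the gain over doubling scales, and Lemma \ref{switch} exchanges the caps.

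Several other ingredients are borrowed. Decoupling slabs in lower dimension is from \cite{bg,bd}. Freezing the direction of a tube on each block of scales is from Guth \cite{guth}. Our hull norms are iterated mixed norms in the sense of Pisier \cite{pisier}. The products in Section \ref{hull} are made of Connes cocycles, and applying the three lines theorem to such products is a standard method for entropy inequalities; see for example \cite{sbt}.

\subsection{Plan of the paper}
Section \ref{resc} contains reductions, Section \ref{hull} constructs the operators $\bX_Y$, and Section \ref{ortho} proves (2). Theorem \ref{main} is proved in Section \ref{proof} and the corollaries in Section \ref{cors}.

\section{Rescaling and first reductions}\label{resc}
The set \eqref{cap} lies in a parallelepiped whose double lies in a set of the same form with a larger $A$. So there is a smooth $\beta_\theta$, equal to $1$ on \eqref{cap} and supported in that double, with $\nms{\check\beta_\theta}_1\lsm1$. The map $(h_\theta)\mapsto\sum_\theta\check\beta_\theta*h_\theta$ has norm $O(1)$ from $l^2(L^2)$ to $L^2$. By interpolation it suffices to prove Theorem \ref{main} at the endpoint exponent, for every $A$. We assume the theorem in all dimensions below $d$, and write $D:=D_p$.

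\subsection{Two basic estimates}
\begin{lemma}[Parabolic rescaling]\label{parab}
Let $\delta\leq\sigma\leq1$, let $I$ lie in the closed ball of radius $\sigma$ about $\xi_0$, and let $O$ be an orthogonal matrix. Put $T(x,t):=(\sigma O(x+2t\xi_0),\sigma^2t)$ and define $\tilde f_\theta$ by
$$f_\theta(x,t)=e(\xi_0\cdot x+|\xi_0|^2t)\,|\det T|^{1/p}\tilde f_\theta(T(x,t)).$$
The functions $\tilde f_\theta$, $\theta\in I$, reindexed by $O(\theta-\xi_0)/\sigma$, form a $\delta/\sigma$-family. Hence $\nms{f_I}_p\leq D(\delta/\sigma)(\sum_{\theta\in I}\nms{f_\theta}_p^2)^{1/2}$.
\end{lemma}
\begin{proof}
The new frequencies are $\xi'=O(\xi-\xi_0)/\sigma$ and $\eta'=(\eta-2\xi_0\cdot\xi+|\xi_0|^2)/\sigma^2$. They satisfy $\eta'-|\xi'|^2=(\eta-|\xi|^2)/\sigma^2$, and $L^p$ norms are unchanged.
\end{proof}

A \emph{slab} of thickness $\kappa$ parallel to $V_j$ is the union of the cubes of the grid of side $\kappa$ in $\R^d$ that have a given projection onto the last $d-j$ coordinates.

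\begin{lemma}[Slab decoupling]\label{slab}
Let $j<d$ and $\delta\leq\kappa\leq1$, and let $\Sigma$ be such a slab, made up of the cubes $I$. Let $Z$ be a bounded matrix-valued function that is constant on the cubes of the grid of side $R\geq\kappa^{-2}$ in $\R^n$. With $\omega(y):=(1+|y|/R)^{-2n}$,
$$\nms{Zf_\Sigma}_p^2\lsm_\vep\kappa^{-\vep}\sum_{I\subset\Sigma}\sum_{y\in R\Z^n}\omega(y)\nms{Zf_I(\cdot+y)}_p^2.$$
\end{lemma}
\begin{proof}
For a cube $B$ of the spatial grid, let $Z_B$ be the value of $Z$ on $B$. Let $\varphi_B$ be a Schwartz function adapted to $B$, with $|\varphi_B|\geq1$ on $B$ and spectrum in the ball of radius $1/R$. Put $g_I:=\varphi_BZ_Bf_I$, and write $\xi=(\xi',\xi'')\in\R^j\times\R^{d-j}$. After a modulation and a shear we may assume that $|\xi''|\lsm\kappa$ on the spectrum of every $g_I$, and then $|\eta-|\xi'|^2|\lsm\kappa^2$ there. For fixed $x''$, apply Theorem \ref{main} in dimension $j$, after a dilation by a constant. This is allowed since $p\leq2(j+2)/j$; if $j=0$ there is only one cube. Minkowski's inequality in $x''$ gives
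$$\nms{Zf_\Sigma}_{L^p(B)}^2\lsm_\vep\kappa^{-\vep}\sum_I\nms{g_I}_p^2\lsm\kappa^{-\vep}\sum_I\sum_y\omega(y)\nms{Zf_I(\cdot+y)}_{L^p(B)}^2.$$
Take the $l^q$ norm over $B$ and use the triangle inequality.
\end{proof}

\subsection{Admissible sequences}
Fix $0<\ld\leq1$ and a nonprincipal ultrafilter on the positive integers $L$. All limits in $L$ are taken along it, and we often omit the index $L$.

\begin{defn}
A sequence $f=(f^L)$ of $\delta_L$-families, with any matrix sizes, is \emph{admissible} if $L^{-1}\log(1/\delta_L)\to\infty$ and there are measures $\nu_L$ on $\R^d$ of mass at most $1$ such that
\begin{equation}\label{adm}
\nms{f_I^L}_p\leq\sigma^\ld\nu_L(I)^{1/2}
\end{equation}
whenever $I$ lies in a closed ball of radius $\sigma\in[\delta_L,1]$. We put $\nu(I):=\lim\nu_L(I)$.
\end{defn}

Translates of admissible sequences are admissible. If $I,\xi_0,\sigma,O$ in Lemma \ref{parab} do not depend on $L$, then the rescaling of $f_I$ is $\sigma^\ld\nu_L(I)^{1/2}$ times an admissible sequence.

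\begin{prop}\label{vanish}
Every admissible sequence satisfies $\lim\nms{f^L}_p=0$.
\end{prop}

This implies Theorem \ref{main}. Indeed, suppose that $\delta^\ld D(\delta)$ is unbounded. It is bounded on each interval $[\delta_0,1]$, so we can choose $\delta_L\leq e^{-L^2}$ with $D(\delta_L/\sigma)\leq2\sigma^\ld D(\delta_L)$ for all $\sigma\in[\delta_L,1]$. Take $\delta_L$-families with $\sum_\theta\nms{f_\theta}_p^2=(2D(\delta_L))^{-2}$ and $\nms{f}_p\geq1/4$. Let $\nu_L$ be the probability measure giving $\theta$ a mass proportional to $\nms{f_\theta}_p^2$. By Lemma \ref{parab} the sequence is admissible, contrary to Proposition \ref{vanish}.

\section{Hull norms and commuting operators}\label{hull}
We fix a large integer $K$ and a number $R>0$, both independent of $L$.

\subsection{Averages over plates}
Let $\mu_P$ be the uniform probability measure on a symmetric convex body $P\subset\R^n$. For positive matrix-valued functions we write $g\preceq h$ if $g\leq C\,h*\mu$ for some probability measure $\mu$ and some $C=C(d,A)$. This relation can be composed, is preserved by convolution with a positive measure, and implies $\tau(g)\leq C\tau(h)$.

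A partition of $\R^n$ is \emph{modelled on} $P$ if its cells have volume $\gtrsim|P|$ and any two points of a cell differ by an element of $CP+\Gamma$, where $C=O(1)$ and $\Gamma$ is a fixed symmetric set of $O(1)$ vectors.

\begin{lemma}\label{avg}
Let $g,h\geq0$.
\begin{enumerate}
\item[(a)] If $P\subset M(P_1+P_2)$ with $M\geq1$, then $g*\mu_{P_1}*\mu_{P_2}\preceq M^ng*\mu_P$. If $P_1\subset CP$ with $C=O(1)$, then $g*\mu_P\preceq g*\mu_P*\mu_{P_1}$.
\item[(b)] Let $E$ average over the cells of a partition modelled on $P$. Then $Eg\preceq g*\mu_P\preceq Eg$. If $h\preceq g*\mu_P$, there is an $h'\geq h$, constant on cells, with $h'\preceq g$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $P'\subset MP''$, then $\mu_{P''}\leq(M+1)^n\mu_{P'}*\mu_{(M+1)P''}$. In particular, convolution with $\mu_{CP}$ is dominated, in the sense of $\preceq$, by convolution with $\mu_P$. The same inequality then gives the second claim in (a). It gives the first once we know that $\mu_{P_1}*\mu_{P_2}\lsm\mu_{P_1+P_2}$. To see this, note that $|P_1\cap(x+P_2)|\leq2^n|P_1\cap P_2|$ for all $x$. Also $2P_1\cap(x+2P_2)$ contains a translate of $P_1\cap P_2$ for each $x\in P_1+P_2$, and integrating in $x$ gives $|P_1+P_2||P_1\cap P_2|\leq4^n|P_1||P_2|$.

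For (b), let $\mu'$ be the convolution of $\mu_{(C+1)P}$ with the uniform measure on $\Gamma$. If $x,y$ lie in one cell, then
$$Eg(x)\lsm g*\mu'(x),\qquad g*\mu_P(x)\lsm(Eg)*\mu'(x),\qquad g*\mu_P(x)\lsm g*\mu'(y).$$
For the second inequality, use that all cells meeting $x+P$ lie in $x+(C+1)P+\Gamma$. The first two inequalities give $Eg\preceq g*\mu_P\preceq Eg$. If $h\lsm g*\mu*\mu_P$, the third allows us to take for $h'$ a constant multiple of $E(g*\mu*\mu')$.
\end{proof}

The \emph{cubes of level $k$} are those of the grid of side $RK^k$ in $\R^n$. Let $E_k$ average over them, and let $B_k$ be the ball of radius $RK^k$ about $0$. We consider the subspaces
$$V=V_j,\qquad W=V_j+\R v(\xi)\quad(|\xi|\leq2),\qquad\R^n.$$
Label the cubes of level $k$ inside a cube of level $k+1$ by $(y,t)\in\{0,\dots,K-1\}^{d+1}$. A \emph{$V$-plate of level $k$} is the union of those with given $t$ and given $y_{j+1},\dots,y_d$. A \emph{$W$-plate} is the union of those with given residues $y_s+\lfloor2t\xi_s\rfloor\pmod K$ for $j<s\leq d$. An \emph{$\R^n$-plate} is the whole cube of level $k+1$. These three partitions are nested, and for $j=d$ the last two agree. For each of the three subspaces $Y$, the $Y$-plates are modelled on
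$$T_k^Y:=B_k+K(B_k\cap Y),$$
with $\Gamma$ accounting for the reduction modulo $K$. Let $E_k^Y$ average over the $Y$-plates of level $k$.

\subsection{The operators}
For $\psi\in L^2$ and $N\geq1$, let $\nms{\psi}_{Y,N}^2$ be the infimum of $\tau(m_{N-1})$ over all sequences such that
\begin{equation}\label{chain}
m_{-1}=\psi\psi^*,\qquad m_k\geq E_km_{k-1},\qquad m_k=E_k^Ym_k\qquad(0\leq k<N).
\end{equation}
This \emph{hull norm} is a norm, because $(\psi+\phi)(\psi+\phi)^*\leq(1+s)\psi\psi^*+(1+s^{-1})\phi\phi^*$ for $s>0$. As $E_kg\leq K^nE_k^Yg$ for $g\geq0$, we have
\begin{equation}\label{trivial}
\nms{\psi}_2\leq\nms{\psi}_{Y,N}\leq K^{nN/2}\nms{\psi}_2.
\end{equation}
For the same reason, replacing $R$ by $RK$ changes the hull norm by a factor bounded in terms of $K$: one adds a term at one end of \eqref{chain} and removes one at the other.

Given a sequence of matrix sizes, let $\HH$ be the ultraproduct of the corresponding spaces $L^2$. This is the Hilbert space of bounded sequences $\psi=(\psi_L)$, with inner product $\lim\ip{\psi_L}{\phi_L}$, modulo null vectors. Put
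$$H:=\lceil8n/\ld\rceil,\qquad N_\ell:=2^\ell L,\qquad\Lambda_\ell:=N_\ell\log K\qquad(1\leq\ell\leq H+1).$$
Let $\HH_{Y,\ell}(a)$ be the closure of the subspace of vectors having a representative with $\nms{\psi_L}_{Y,N_\ell}=O(e^{a\Lambda_\ell/2})$. Let $\bA_{Y,\ell}$ be the self-adjoint operator whose spectral subspace for $(-\infty,a]$ is $\bigcap_{a'>a}\HH_{Y,\ell}(a')$. By \eqref{trivial}, $0\leq\bA_{Y,\ell}\leq n$. Finally put
$$\bX_Y:=\frac1H\sum_{\ell=1}^H\Big(\bA_{Y,\ell}-\frac{\dim Y}{n}\bA_{\R^n,\ell}\Big).$$
Then $\nms{\bX_Y}\leq n$ and $\bX_{\R^n}=0$. Also $\bX_{V_0}=0$, because $\nms{\psi}_{V_0,N}=\nms{\psi}_2$. None of these operators changes when $R$ is replaced by $RK$, so we may assume $R\geq K$ whenever convenient. We denote spectral subspaces by expressions such as $\{\bX_Y\leq a\}$.

\subsection{A product formula}
Fix $V\subset W\subset\R^n$ as above, and list the averages in order:
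$$F_{3k}:=E_k,\qquad F_{3k+1}:=E_k^V,\qquad F_{3k+2}:=E_k^W.$$
Put $t_*:=3N_{H+1}$. Let $S_{V,\ell}$, $S_{W,\ell}$, $S_{\R^n,\ell}$ consist of the integers $3k+s$ with $0\leq k<N_\ell$ and, respectively, $s=1$, $s\in\{1,2\}$, $s\in\{1,2,3\}$.

A \emph{reference} is a sequence $\rho=E_0\rho\geq0$ with $\tau(\rho)=O(1)$. It \emph{controls} $\psi$ if $E_0(\psi\psi^*)\leq C\rho$ with $C$ independent of $L$. We always enlarge $\rho$, by adding a small positive multiple of the identity on each cube of level $N_{H+1}$, so that $\rho$ is invertible and its largest and smallest eigenvalues on each such cube have a ratio bounded in terms of $L$. This can be done while adding at most $1$ to $\tau(\rho)$.

Put $\rho_t:=F_t\rho$. For $z\in\C^{t_*}$ define
$$u_t:=\rho_t^{-z_t}\rho_{t-1}^{z_t},\qquad U_t:=u_{t_*}\cdots u_{t+2}u_{t+1},\qquad U:=U_0,$$
with $U_{t_*}:=1$. Then $F_tU_t=U_t$. For fixed $L$, the matrix function $U$ is entire in $z$, bounded when $\Re z$ is bounded, and unitary when $\Re z=0$.

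\begin{lemma}\label{cocycle}
Let $P_t:=U_tU_t^*$ and $G_t:=U_t\rho_tU_t^*$.
\begin{enumerate}
\item[(a)] If $\Re z_t=0$, then $P_{t-1}=P_t$ and $F_tG_{t-1}=G_t$.
\item[(b)] If $\Re z_t=1/2$, then $F_tP_{t-1}=P_t$.
\item[(c)] If $\Re z_t=-1/2$, then $G_{t-1}=G_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $s:=\Re z_t$ and $\Phi:=U_t\rho_t^{-z_t}$, we have $P_{t-1}=\Phi\rho_{t-1}^{2s}\Phi^*$ and $G_{t-1}=\Phi\rho_{t-1}^{1+2s}\Phi^*$. The function $\Phi$ is constant on the cells of $F_t$, and $F_t\rho_{t-1}=\rho_t$. All three claims follow.
\end{proof}

For $\zeta=(\zeta_{Y,\ell})$, let $U(\zeta)$ denote $U$ at $z:=\sum_{Y,\ell}\zeta_{Y,\ell}\Lambda_\ell^{-1}1_{S_{Y,\ell}}$. For $\chi\in C_c^\infty(\R)$ put $\tilde\chi(s):=\int\chi(a)e^{-sa}\,da$. If $\chi$ is supported in $[a_1,a_2]$, then for $\Lambda\geq1$ and real $\alpha$, integration by parts gives
\begin{equation}\label{laplace}
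|\tilde\chi(\tfrac\Lambda2+i\alpha)|\lsm_\chi\frac{e^{-a_1\Lambda/2}}{1+\alpha^2},\qquad|\tilde\chi(-\tfrac\Lambda2+i\alpha)|\lsm_\chi\frac{e^{a_2\Lambda/2}}{1+\alpha^2}.
\end{equation}

\begin{lemma}\label{implement}
The operators $\bA_{Y,\ell}$, for $Y\in\{V,W,\R^n\}$ and $\ell\leq H+1$, commute. Let $c=(c_{Y,\ell})$ be real, $\bY:=\sum c_{Y,\ell}\bA_{Y,\ell}$, and $\chi\in C_c^\infty(\R)$. Put
\begin{equation}\label{Zdef}
Z:=\frac1{2\pi}\int_\R\tilde\chi(i\alpha)U(i\alpha c)\,d\alpha.
\end{equation}
Then $Z=E_0Z$, $\nms{Z}_\infty\lsm_\chi1$, and $Z\psi=\chi(\bY)\psi$ in $\HH$ for every $\psi$ controlled by $\rho$.
\end{lemma}
\begin{proof}
Fix one pair $(Y,\ell)$ and write $N,\Lambda,\bA$ for $N_\ell,\Lambda_\ell,\bA_{Y,\ell}$. Give all other coordinates of $\zeta$ fixed imaginary values, and let $\Psi(s):=U(\zeta)\psi$ with $\zeta_{Y,\ell}=s$.

If $\Re s=-\Lambda/2$, then $\Re z=-\frac12 1_{S_{Y,\ell}}$. By Lemma \ref{cocycle}(a) and (c), $G_{3k}$ is constant on $Y$-plates of level $k$ and $E_{k+1}G_{3k}=G_{3k+3}$ for $k<N$. Also $E_0(\Psi\Psi^*)\leq CG_0$ and $\tau(G_{3N})=\tau(\rho)$. Taking $m_k=CG_{3k}$ in \eqref{chain},
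\begin{equation}\label{left}
\nms{\Psi(s)}_{Y,N}\lsm1\qquad(\Re s=-\Lambda/2).
\end{equation}
If $\Re s=\Lambda/2$, then (a) and (b) give $E_k^YP_{3k}=P_{3k+3}$ for $k<N$, and $P_{3N}=1$. For any sequence \eqref{chain} belonging to a function $\phi$,
$$\tau(P_{3k}m_{k-1})\leq\tau(P_{3k}m_k)=\tau(P_{3k+3}m_k).$$
Hence $\nms{U^*\phi}_2^2=\tau(P_0m_{-1})\leq\tau(m_{N-1})$, and so
\begin{equation}\label{right}
|\ip{\Psi(s)}{\phi}|\lsm\nms{\phi}_{Y,N}\qquad(\Re s=\Lambda/2).
\end{equation}
By \eqref{trivial}, $\nms{\Psi(s)}_2\lsm e^{n\Lambda/2}$ on both lines, while $\nms{\Psi(i\alpha)}_2=\nms{\psi}_2$. The three lines theorem bounds $\nms{\Psi(s)}_2$ for $|\Re s|\leq1$, uniformly in $L$. So $\alpha\mapsto\Psi(i\alpha)$ is Lipschitz uniformly in $L$, and integration against a Schwartz function of $\alpha$ commutes with the passage to $\HH$.

Let $\chi$ be supported in $[a_1,a_2]$ and put $\Psi[\chi]:=\int\tilde\chi(i\alpha)\Psi(i\alpha)\,d\alpha$. Moving the contour to $\Re s=-\Lambda/2$ and using \eqref{laplace} and \eqref{left} shows that $\Psi[\chi]\in\HH_{Y,\ell}(a_2)$. Moving it to $\Re s=\Lambda/2$ and using \eqref{right} shows that $\Psi[\chi]\perp\HH_{Y,\ell}(a)$ for all $a<a_1$. Consequently, if $\phi\in\{a<\bA\leq a+\vep\}$, the bounded function $\alpha\mapsto\ip{\Psi(i\alpha)}{\phi}$ involves only the frequencies $e^{i\alpha a'}$ with $a\leq a'\leq a+\vep$. Bernstein's inequality gives
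$$|\ip{\Psi(i\alpha)}{\phi}-e^{i\alpha a}\ip{\Psi(0)}{\phi}|\lsm\vep|\alpha|\nms{\phi},$$
and therefore $|\ip{\Psi(i\alpha)-e^{i\alpha\bA}\Psi(0)}{\phi}|\lsm\vep|\alpha|\nms{\phi}$. An arbitrary $\phi$ is an orthogonal sum of $O(1/\vep)$ such vectors, so for it the same bound holds with $\vep^{1/2}$ in place of $\vep$. Letting $\vep\to0$, we get $\Psi(i\alpha)=e^{i\alpha\bA}\Psi(0)$.

Apply this to one coordinate at a time. We find that $U(ic)\psi$ is obtained by applying the unitaries $\exp(ic_{Y,\ell}\bA_{Y,\ell})$ to $\psi$, \emph{in any order}. Every $\psi$ is controlled by some reference, so these unitary groups commute. Thus $U(i\alpha c)\psi=e^{i\alpha\bY}\psi$, and Fourier inversion finishes the proof.
\end{proof}

\section{An $L^2$ orthogonality argument}\label{ortho}
In this section $|\xi_0|\leq2$, $V=V_j$ with $0\leq j\leq d$, $W=V+\R v(\xi_0)$, and $R\geq K$. The constant $C$ depends only on $d$ and $A$, while $C_R$ may also depend on $R$.

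\begin{lemma}\label{orth}
Let $g=\sum_Qg_Q$, where $Q$ runs over the cubes of the grid of side $\sigma:=(RK^N)^{-1}$ in $\R^d$ that lie within $O(1/K)$ of $\xi_0$. Suppose that $g_Q\in L^2$ has spectrum within $O(\sigma)$ of the part of the paraboloid above $Q$. Let $w_0,\dots,w_N\geq0$ satisfy
\begin{equation}\label{weights}
E_k^Vw_k=w_k,\qquad E_k^Ww_k\leq w_{k+1}\qquad(0\leq k<N),\qquad E_Nw_N=w_N.
\end{equation}
Then there are a function $h=E_0h\geq gg^*$ and a probability measure $\mu$ with
$$\tau(w_0h)\leq C_RC^N\sum_Q\tau\big(w_N\,[(g_Qg_Q^*)*\mu]\big).$$
\end{lemma}
\begin{proof}
For a grid cube $I$ of side $(RK^k)^{-1}$ put $g_I:=\sum_{Q\subset I}g_Q$, and let $S_k:=\sum_Ig_Ig_I^*$. Let $k<N$. The spectrum of $g_I$ has diameter $O((RK^k)^{-1})$. On it the quantity $v(\xi_0)\cdot(\xi,\eta)=|\xi-\xi_0|^2-|\xi_0|^2+O(\sigma)$ varies by $O((RK^{k+1})^{-1})$. So $g_I$ is reproduced by convolution with a modulated Schwartz kernel adapted to the tube
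$$\Pi_k:=B_k+[-RK^{k+1},RK^{k+1}]v(\xi_0).$$
These kernels have a common integrable majorant that is essentially constant on translates of $\Pi_k$. By \eqref{cs},
\begin{equation}\label{locconst}
S_k\preceq S_k*\mu_{\Pi_k}.
\end{equation}
Next, majorize $\mu_{B_{k+1}}$ by a constant multiple of a probability density $\varphi$ with spectrum in the ball of radius $(RK^{k+1})^{-1}$. For cubes $I',I''$ of the next finer grid, $(g_{I'}g_{I''}^*)*\varphi=0$ unless they are $O(1)$ cubes apart. By \eqref{cs} again,
\begin{equation}\label{ltwo}
S_k*\mu_{B_{k+1}}\preceq S_{k+1}.
\end{equation}

Let $G:=S_k*\mu$ for a probability measure $\mu$. Since $T_k^W\subset C(\Pi_k+T_k^V)$, \eqref{locconst} and Lemma \ref{avg} give $E_k^VG\preceq S_k*\mu_{T_k^W}$. Hence there is a $G'\geq E_k^VG$, constant on $W$-plates, with $G'\preceq S_k$. By \eqref{weights},
$$\tau(w_kG)=\tau(w_kE_k^VG)\leq\tau(w_kG')\leq\tau(w_{k+1}G')=\tau(w_{k+1}E_{k+1}G').$$
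By Lemma \ref{avg} and \eqref{ltwo}, $E_{k+1}G'\preceq S_{k+1}$. Thus $\tau(w_k[S_k*\mu])\leq C\tau(w_{k+1}[S_{k+1}*\mu'])$ for some probability measure $\mu'$.

Finally, $gg^*\leq C_RS_0$. By \eqref{locconst} and Lemma \ref{avg}, $S_0$ has a majorant that is constant on cubes of level $0$ and is $\preceq S_0$. Take $h$ to be $C_R$ times this majorant, and iterate the preceding inequality $N$ times.
\end{proof}

From now on $b$ denotes a sequence of matrix-valued functions with $\nms{b_L}_{2r}\leq1$. If $f$ is admissible, each $f_Ib$ is a vector of norm at most $1$ in $\HH$.

\begin{prop}\label{key}
Let $K$ be sufficiently large in terms of $d,A,\ld$. Let $f$ be admissible and let $J$ be a cube of side $1/K$ centered at $\xi_0$. Then
$$f_Jb\in\{\bX_W-\bX_V\leq-\ld/4\}.$$
\end{prop}
\begin{proof}
Let $\psi:=f_Jb$ and take a reference $\rho$ that controls it. Fix $\ell\leq H$, and write $N:=N_\ell$, $\Lambda:=\Lambda_\ell$, $\sigma:=(RK^N)^{-1}$. For large $L$ we have $\sigma\geq\delta_L$. Partition $J$ into sets $I$ by the grid of side $\sigma$. As in Section \ref{resc}, choose smooth multipliers $\beta_I$, equal to $1$ on the spectrum of $f_I$ and supported in $\sigma\times\dots\times\sigma\times\sigma^2$ caps enlarged by a constant, with $\nms{\check\beta_I}_1\lsm1$. For arbitrary $h_I$ and $b'$, put $g:=\sum_I\check\beta_I*h_I$ and consider
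$$\mathcal{B}_z:=\ip{U\psi}{gb'}.$$
We estimate this form at two values of $\Re z$, namely
$$z^A:=\tfrac12\big(1_{S_{W,\ell+1}}-1_{S_{V,\ell+1}}\big),\qquad z^B:=\tfrac12\big(1_{S_{W,\ell}}-1_{S_{V,\ell}}-1_{S_{\R^n,\ell}}\big).$$

Suppose that $\Re z=z^A$. By Lemma \ref{cocycle}(a) and (b), $w_k:=P_{3k}$ satisfies \eqref{weights} with $2N$ in place of $N$, and $w_{2N}=1$. The spectrum of $g$ lies within $O(\sigma^2)$ of the paraboloid, and $\sigma^2\leq(RK^{2N})^{-1}$. So we may cut $g$ into orthogonal pieces by the grid of side $(RK^{2N})^{-1}$ and apply Lemma \ref{orth}. This gives $\nms{U^*g}_2^2=\tau(w_0gg^*)\leq C_RC^N\nms{g}_2^2$, whence
\begin{equation}\label{endA}
|\mathcal{B}_z|\leq\nms{\psi}_2\nms{U^*g}_2\nms{b'}_\infty\leq C_RC^N\Big(\sum_I\nms{h_I}_2^2\Big)^{1/2}\nms{b'}_\infty.
\end{equation}

Suppose that $\Re z=z^B$. For $k<N$, the real part of $z_t$ is $-1/2$ at $t=3k+1$ and $t=3k+3$, and it vanishes at $t=3k+2$. By Lemma \ref{cocycle}(a) and (c), $w_k:=G_{3k}$ satisfies \eqref{weights}, and $\tau(w_N)=\tau(\rho)$. Apply Lemma \ref{orth} to the pieces $\check\beta_I*h_I$. Since $U$ and $h$ are constant on cubes of level $0$,
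$$\nms{g^*U\psi}_2^2\leq\tau(U\psi\psi^*U^*h)\lsm\tau(w_0h)\leq C_RC^N\sum_I\nms{h_I}_\infty^2.$$
Therefore
\begin{equation}\label{endB}
|\mathcal{B}_z|\leq C_RC^N\Big(\sum_I\nms{h_I}_\infty^2\Big)^{1/2}\nms{b'}_2.
\end{equation}

Both estimates are uniform in the imaginary part of $z$. Stein interpolation, with weight $1/q$ on \eqref{endA} and $1/r$ on \eqref{endB}, gives
$$|\mathcal{B}_z|\leq C_RC^N\Big(\sum_I\nms{h_I}_p^2\Big)^{1/2}\nms{b'}_{2r}\qquad\Big(\Re z=\frac{z^A}{q}+\frac{z^B}{r}\Big).$$
Taking $h_I=f_I$ and $b'=b$, and using \eqref{adm}, we obtain for such $z$
\begin{equation}\label{gain}
|\ip{U\psi}{\psi}|\leq C_RC^NK^{-\ld N}.
\end{equation}

Put $\bT_\ell:=\bA_{W,\ell}-\bA_{V,\ell}$ and
$$\bY_\ell:=\frac2q\bT_{\ell+1}+\frac1r(\bT_\ell-\bA_{\R^n,\ell}),$$
and let $c$ be the coefficient vector of $\bY_\ell$. As $\Lambda_{\ell+1}=2\Lambda$, \eqref{gain} applies to $U(sc)$ when $\Re s=\Lambda/2$. Let $\chi\in C_c^\infty$ be supported in $[-\ld,\infty)$. Move the contour in \eqref{Zdef} to this line. Lemma \ref{implement}, \eqref{laplace} and \eqref{gain} give
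$$|\ip{\chi(\bY_\ell)\psi}{\psi}|\lsm_{\chi,R}\lim\,(CK^{-\ld/2})^N=0$$
if $K$ is large. Hence $\psi\in\{\bY_\ell\leq-\ld\}$ for every $\ell\leq H$.

All these operators commute, and since $2/q+1/r=n/r$,
$$\frac1H\sum_{\ell=1}^H\bY_\ell=\frac nr(\bX_W-\bX_V)+\frac{2}{qH}(\bT_{H+1}-\bT_1).$$
The last term has norm at most $4n/H\leq\ld/2$. As $r/n>1/2$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
It remains to prove Proposition \ref{vanish}. For $0\leq j\leq d$ define
$$\Theta_j(a):=\sup\nms{1_{(-\infty,a]}(\bX_{V_j})fb}_\HH,$$
where the supremum is over all admissible $f$, all $b$, and all $R>0$. This number depends on $K$, is nondecreasing in $a$, and is at most $1$.

\subsection{Passing to the coordinates of a cap}
Let $B$ be the unit ball of $\R^n$.

\begin{lemma}\label{switch}
Let $Y$ be one of the subspaces $V,W$ of Section \ref{hull}, with $j':=\dim Y\leq d$. Let $I$ lie in the ball of radius $\sigma\leq1$ about $\xi_0$, where $|\xi_0|\leq2$. Suppose that $V'\subset\R^d\times\{0\}$ is a subspace of dimension $j'$, that $M\geq1$, and that
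\begin{equation}\label{incl}
K(B\cap V')\subset M\big(K(B\cap Y)+[-\sigma^{-1},\sigma^{-1}]v(\xi_0)\big).
\end{equation}
Then, with $\gamma:=\log(CM^n)/\log K$ and $C=C(d,A)$, every admissible $f$ satisfies
$$\nms{1_{(-\infty,a]}(\bX_Y)f_Ib}\leq\sigma^\ld\nu(I)^{1/2}\,\Theta_{j'}(a+\gamma).$$
\end{lemma}
\begin{proof}
Choose $O$ taking $V'$ to $V_{j'}$ and let $T$ be as in Lemma \ref{parab}. Removing the modulation and changing variables by $T$ defines a unitary $\mathcal{T}$ on $\HH$. It takes $f_Ib$ to $\sigma^\ld\nu(I)^{1/2}\tilde f\tilde b$, with $\tilde f$ admissible and $\nms{\tilde b}_{2r}\leq1$. In the new variables use the grids with parameter $\sigma R$, and mark the associated objects with a prime. It suffices to show that
\begin{equation}\label{transfer}
\mathcal{T}\{\bX_Y\leq a\}\subset\{\bX'_{V_{j'}}\leq a+\gamma\}.
\end{equation}

Pull the new partitions back by $T$. The cubes and the $V_{j'}$-plates of level $k$ become partitions modelled on
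$$B_k':=B_k+[-\sigma^{-1}RK^k,\sigma^{-1}RK^k]v(\xi_0)\quad\text{and}\quad T_k':=B_k'+K(B_k\cap V').$$
By \eqref{incl}, $T_k'\subset2M(T_k^Y+B_k')$. Given a sequence \eqref{chain} for $\psi$ and $Y$, we construct such a sequence $m_k'$ for the new partitions, starting from $m'_{-1}=\psi\psi^*$. Lemma \ref{avg} gives
$$m_{k-1}*\mu_{B_k}\preceq E_km_{k-1}\leq m_k\preceq m_k*\mu_{T_k^Y},$$
and then
$$m_{k-1}*\mu_{B_k'}\preceq m_{k-1}*\mu_{B_k}*\mu_{B_k'}\preceq m_k*\mu_{T_k^Y}*\mu_{B_k'}\preceq M^nm_k*\mu_{T_k'}.$$
Suppose that $m'_{k-1}\leq\Gamma_k\,m_{k-1}*\mu$ for a number $\Gamma_k$ and a probability measure $\mu$. Then $E_k'm'_{k-1}\preceq\Gamma_kM^nm_k*\mu_{T_k'}$. By Lemma \ref{avg}(b), there is an $m_k'\geq E_k'm'_{k-1}$, constant on the new plates, with $m_k'\leq CM^n\Gamma_k\,m_k*\mu'$. After $N$ steps, $\tau(m'_{N-1})\leq(CM^n)^N\tau(m_{N-1})$. Hence, for all real $s$,
\begin{equation}\label{transferA}
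\mathcal{T}\{\bA_{Y,\ell}\leq s\}\subset\{\bA'_{V_{j'},\ell}\leq s+\gamma\}.
\end{equation}

Next, $\nms{\psi}_{\R^n,N}^2$ is simply the infimum of $\tau(m)$ over $m=E_Nm\geq E_0(\psi\psi^*)$. At each level, the old and the new cubes have volumes comparable in terms of $\sigma$, and each cube of one kind meets $O_\sigma(1)$ of the other kind. So the old and new norms for $\R^n$ are comparable uniformly in $N$, and $\mathcal{T}\bA_{\R^n,\ell}=\bA'_{\R^n,\ell}\mathcal{T}$.

Now split a vector of $\{\bX_Y\leq a\}$ by the joint spectral measure of the commuting operators $\bA_{Y,\ell}$, $\bA_{\R^n,\ell}$, using cubes of side $\vep$. By \eqref{transferA} and the last identity, $\mathcal{T}$ maps each piece into $\{\bX'_{V_{j'}}\leq a+\gamma+2\vep\}$. Letting $\vep\to0$ proves \eqref{transfer}.
\end{proof}

\subsection{The recursion}
Take $K=K_0^{k_0}$, where $k_0:=\lceil8n/\ld\rceil$ and $K_0$ is a large integer. Put $\kappa:=1/K_0$.

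\begin{lemma}\label{recursion}
If $K_0$ is large, then $\Theta_d(a)=0$ for $a<\ld/4$. If $j<d$, $|a|\leq1$, $0<\vep<1$, and $K_0$ is large in terms of $d,A,\ld,\vep$, then
\begin{equation}\label{rec}
\Theta_j(a)^2\leq CK_0^{-\ld}\,\Theta_j(a+2\vep)^2+CK^{2d}\,\Theta_{j+1}(a),
\end{equation}
with $C=C(d,A,\ld)$.
\end{lemma}
\begin{proof}
Let $f$ be admissible and $R\geq K$. The letters $J,J'$ denote grid cubes of side $1/K$ meeting the unit ball, and there are $O(K^d)$ of them. If $j=d$, then $W=\R^n$ in Proposition \ref{key}. So every $f_Jb$ lies in $\{\bX_{V_d}\geq\ld/4\}$, which proves the first assertion.

Let $j<d$, $V:=V_j$ and $\Pi:=1_{(-\infty,a]}(\bX_V)$. Divide $\R^d$ into slabs $\Sigma$ of thickness $\kappa$ parallel to $V$. Each slab touches $O(1)$ others, so
\begin{equation}\label{split}
\nms{\Pi fb}^2\lsm\sum_\Sigma\nms{\Pi f_\Sigma b}^2+\sum_{J,J'}|\ip{\Pi f_{J'}b}{f_Jb}|,
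\end{equation}
where the last sum is over pairs lying in slabs that do not touch.

\emph{Separated pairs.} Let $\xi_0,\xi'$ be the centers of $J,J'$ and put $W:=V+\R v(\xi')$. By Lemma \ref{implement}, $\Pi$ commutes with $\bX_W$. Proposition \ref{key}, applied to $J'$, therefore shows that
$$\Pi f_{J'}b\in\{\bX_W\leq a-\ld/4\}.$$
Let $V':=V+\R(v(\xi_0)-v(\xi'))$. This is a subspace of $\R^d\times\{0\}$ of dimension $j+1$. The vector $v(\xi_0)-v(\xi')$ has distance at least $\kappa$ from $V$, so each unit vector of $V'$ has the form
$$\big(w-\alpha v(\xi')\big)+\alpha v(\xi_0),\qquad w\in V,\quad|w|+|\alpha|\lsm K_0.$$
Thus \eqref{incl} holds for $Y=W$ with $\sigma=\sqrt d/K$ and $M=O(K_0)$. For large $K_0$ the resulting $\gamma$ is at most $2n/k_0\leq\ld/4$. By Lemma \ref{switch},
\begin{equation}\label{far}
|\ip{\Pi f_{J'}b}{f_Jb}|\leq\nms{1_{(-\infty,a-\ld/4]}(\bX_W)f_Jb}\leq\Theta_{j+1}(a).
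\end{equation}

\emph{A single slab.} Let $I$ run over the cubes of side $\kappa$ in $\Sigma$ that meet the unit ball, and let $y\in R\Z^n$. Put $g_{I,y}:=f_I(\cdot+y)$ and $h_{I,y}:=(g_{I,y}g_{I,y}^*)^{p/2}$. With $\omega$ as in Lemma \ref{slab}, take a reference
$$\rho\geq E_0\Big(f_\Sigma bb^*f_\Sigma^*+\sum_{I,y}\omega(y)h_{I,y}\Big).$$
Choose $\chi\in C_c^\infty$ with $0\leq\chi\leq1$, equal to $1$ on $[-n,a]$ and to $0$ on $[a+\vep,\infty)$. Let $Z$ be the multiplier \eqref{Zdef} for $\bY=\bX_V$. Since $R\geq K\geq\kappa^{-2}$, Lemmas \ref{implement} and \ref{slab} give
\begin{equation}\label{oneslab}
\nms{\Pi f_\Sigma b}^2\leq\lim\nms{Zf_\Sigma b}_2^2\leq\lim\nms{Zf_\Sigma}_p^2\lsm K_0^\ld\sum_{I,y}\omega(y)\lim\nms{Zg_{I,y}}_p^2.
\end{equation}
The limit passes inside the sum because $\nms{Zg_{I,y}}_p\lsm_\chi1$ uniformly.

Fix $I,y$ and drop these subscripts. Choose $b'$ with $\nms{b'}_{2r}\leq1$ and $\nms{Zgb'}_2=\nms{Zg}_p$. The reference $\rho$ need not control $gb'$, so let $Z'$ be the multiplier \eqref{Zdef} made from a larger reference that does. Both references control $h^{1/2}$, and hence $\lim\nms{(Z-Z')h^{1/2}}_2=0$ by Lemma \ref{implement}. The three lines theorem, applied to $(Z-Z')h^{s/2}$, gives
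$$\nms{(Z-Z')g}_p=\nms{(Z-Z')h^{1/p}}_p\leq\nms{Z-Z'}_\infty^{1-2/p}\nms{(Z-Z')h^{1/2}}_2^{2/p}\to0.$$
Therefore
$$\lim\nms{Zg}_p=\lim\nms{Z'gb'}_2=\nms{\chi(\bX_V)gb'}\leq\nms{1_{(-\infty,a+\vep]}(\bX_V)gb'}.$$
Apply Lemma \ref{switch} to the translate of $f$, with $Y=V'=V$, $M=1$ and $\sigma=\sqrt d\,\kappa$. Here $\gamma\leq\vep$ for large $K_0$, so
$$\lim\nms{Zg}_p\lsm K_0^{-\ld}\nu(I)^{1/2}\Theta_j(a+2\vep).$$
Insert this in \eqref{oneslab} and sum over $\Sigma$, using $\sum_I\nu(I)\leq1$ and $\sum_y\omega(y)\lsm1$. Together with \eqref{split} and \eqref{far}, this proves \eqref{rec}.
\end{proof}

\subsection{Closing the iteration}
We claim that for each $j$, each $0\leq a<\ld/4$ and each $M>0$,
\begin{equation}\label{claim}
\Theta_j(a)\leq K^{-M}\quad\text{for all sufficiently large }K_0.
\end{equation}
For $j=d$ this is part of Lemma \ref{recursion}. Assume it for $j+1$. Choose $a<a'<\ld/4$ and an integer $s$ with $s\ld>k_0(2M+1)$. Apply \eqref{rec} $s$ times with $\vep=(a'-a)/(2s)$. Since $\Theta_j\leq1$, for large $K_0$ we obtain
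$$\Theta_j(a)^2\leq(CK_0^{-\ld})^s+2CK^{2d}\Theta_{j+1}(a').$$
By the induction hypothesis with exponent $2M+2d+1$, the right side is at most $K^{-2M}$ once $K_0$ is large. This proves \eqref{claim}.

Finally $\bX_{V_0}=0$. Choosing $b$ with $\nms{fb}_2=\nms{f}_p$, we see that every admissible sequence has $\lim\nms{f}_p\leq\Theta_0(0)\leq K^{-1}$ for all large $K_0$. This proves Proposition \ref{vanish}, and with it Theorem \ref{main}. \qed

\section{Proofs of the corollaries}\label{cors}
\begin{proof}[Proof of Corollary \ref{discrete}]
Let $\varphi$ be a Schwartz function with $|\varphi|\geq1$ on $[0,1]^n$ and spectrum in the unit ball. For $\theta=\xi/N$ put
$$f_\theta(x,t):=a_\xi\,e(\theta\cdot x+|\theta|^2t)\,\varphi(x/N^2,t/N^2).$$
This is an $N^{-1}$-family with $A=4$, and $\nms{f_\theta}_p\lsm N^{2n/p}\nms{a_\xi}_{S^p}$. By periodicity, $\nms{f}_p$ is at least $N^{2n/p}$ times the norm to be estimated. Apply Theorem \ref{main}.
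\end{proof}

\begin{proof}[Proof of Corollary \ref{strichartz}]
First let $p\leq2(d+2)/d$ and let $\vartheta$ be rational. There are unitary matrices $u_k$ satisfying the commutation relations, for example twisted shifts on $l^2((\Z/Q\Z)^d)$ with $Q$ a common denominator. The map $U_k\mapsto e(x_k)u_k$ preserves all mixed moments, if matrix-valued functions on $\mathbb{T}^d$ are given the normalized trace. It therefore preserves $L^p$ norms of polynomials. Apply Corollary \ref{discrete} to the matrices $a_\xi u^\xi$.

For fixed coefficients, let $y(t)$ be the polynomial in the statement. The moments of $y(t)^*y(t)$ depend continuously on $\vartheta$, and $\nms{y(t)}_\infty\leq\nms{a}_{l^1}$. Approximating $s^{p/2}$ by polynomials shows that the norm in question is continuous in $\vartheta$. So the estimate holds for all $\vartheta$. For larger $p$, combine the endpoint case with $\nms{y(t)}_\infty\lsm N^{d/2}\nms{a}_{l^2}$.
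\end{proof}

\begin{proof}[Proof of Corollary \ref{incidence}]
Let $p=2(d+2)/d$. For $\xi\in\Omega$, let $a_\xi$ be the $P\times P'$ matrix with entry $1$ where $y-y'=(\xi,|\xi|^2)$ and $0$ elsewhere, padded with zeros to be square. If it has $k_\xi$ nonzero entries, then $\nms{a_\xi}_{S^p}=k_\xi^{1/p}$. We must bound $k:=\sum_\xi k_\xi$. At each $(x,t)$, the sum in Corollary \ref{discrete} is obtained from $\sum_\xi a_\xi$ by multiplying on the left and right by diagonal unitaries. Testing on constant vectors and using H\"older's inequality,
$$\frac{k}{(|P||P'|)^{1/2}}\leq\Big\|\sum_\xi a_\xi\Big\|_{S^p}\lsm_\vep N^\vep\Big(\sum_\xi k_\xi^{2/p}\Big)^{1/2}\leq N^\vep|\Omega|^{\frac12-\frac1p}k^{\frac1p}.$$
Since $\frac12-\frac1p=\frac1{d+2}$ and $1-\frac1p=\frac{d+4}{2(d+2)}$, solving for $k$ gives the result.
\end{proof}

\end{document}
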